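# The Burnside problem for area-preserving diffeomorphisms of the sphere and for diffeomorphisms of the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely generated periodic group of area-preserving $C^{1+\alpha}$ diffeomorphisms of a compact surface is finite. The missing case was the sphere, where the theorem of Hurtado, Kocsard and Rodríguez Hertz requires bounded exponent. We also prove that every finitely generated periodic group of $C^\infty$ diffeomorphisms of the torus or the Klein bottle is finite, without assuming an invariant measure. Both proofs start from the principle that the absence of hyperbolic periodic points forces a priori growth bounds.

## 1. Introduction

A group is *periodic* if each of its elements has finite order. It has *bounded exponent* if these orders are bounded. Ghys and Farb asked whether a finitely generated periodic group acting faithfully on a compact connected manifold must be finite; see [HKR, Question 1.2]. All surfaces below are connected.

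### Previous results

Guelman and Liousse [GL2] gave a positive answer for all compact orientable surfaces other than $S^2$ and $\mathbb T^2$. Counting non-orientable surfaces, four cases remain: $S^2$, $\mathbb{RP}^2$, $\mathbb T^2$ and the Klein bottle. See Seo [Se] for a recent account.

* **The sphere.** Hurtado, Kocsard and Rodríguez Hertz [HKR, Theorem 1.3] proved finiteness for area-preserving $C^\infty$ groups *of bounded exponent*. Finiteness is also known for groups of diffeomorphisms with a finite orbit or with bounded even orders [GL2], and for 2-groups of bounded exponent [Co].
* **The torus.** Guelman and Liousse [GL1] proved finiteness for groups *preserving a probability measure*, and for 2-groups. The case without an invariant measure is recorded as open in [Se].
* **Kazhdan groups.** Lee and Miller [LM] recently proved finiteness for measure-preserving $C^9$ actions of groups with property (T) on closed surfaces.

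### New results

An *area* is a probability measure with positive continuous density.

**Theorem A.** *Let $\alpha>0$. Every finitely generated periodic group of area-preserving $C^{1+\alpha}$ diffeomorphisms of a compact surface is finite.*

**Theorem B.** *Let $M$ be a compact surface other than $S^2$ and $\mathbb{RP}^2$. Every finitely generated periodic subgroup of $\mathrm{Diff}^\infty(M)$ is finite.*

Theorem A is new for $S^2$ and $\mathbb{RP}^2$. It settles the Burnside problem for smooth area-preserving actions on surfaces. Theorem B is new for the torus and the Klein bottle, even for groups of bounded exponent. We do not settle the non-conservative problem on $S^2$ and $\mathbb{RP}^2$, or the problem for homeomorphisms.

Following [HKR], call a group of diffeomorphisms *elliptic* if none of its elements has a hyperbolic fixed point, that is, a fixed point with no eigenvalue of modulus one. Periodic groups are elliptic. Theorems A and B follow from two results about all elliptic groups.

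**Theorem C.** *Let $G$ be a finitely generated elliptic group of orientation- and area-preserving $C^{1+\alpha}$ diffeomorphisms of $S^2$. There are a homomorphism $\rho:G\to\mathrm{SO}(3)$ and smooth diffeomorphisms $\psi_j$ such that $\psi_jg\psi_j^{-1}\to\rho(g)$ uniformly, for every $g\in G$.*

**Theorem D.** *Let $G$ be a finitely generated elliptic group of $C^\infty$ diffeomorphisms of $\mathbb T^2$ homotopic to the identity. Let $\widetilde G\supset\mathbb Z^2$ be the group of all their lifts to $\mathbb R^2$. Then $\widetilde G$ has a left-invariant total preorder whose restriction to $\mathbb Z^2$ is antisymmetric.*

### Method

Avila, Fayad, Le Calvez, Xu and Zhang [AFLXZ] prove rigidity of pseudo-rotations in two steps. A closing lemma turns the absence of hyperbolic periodic points into an a priori growth bound. Plane topology then turns that bound into rigidity. Our proofs for groups have a similar outline. We need only the qualitative form of the first step, which [HKR] established for area-preserving groups.

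On the sphere, [HKR] construct almost invariant metrics by summing over the group, and then uniformize them. The sum requires the group to have subexponential growth. They treat exponential growth separately, and this is where they use bounded exponent. We replace the sum by a supremum and use a compactness argument that needs no assumption on the group.

On the torus, without an invariant area, the closing lemma does not give subexponential growth of derivatives. It still gives subexponential growth of the average length of curves. From this we build a length functional that is almost superharmonic for the random walk on $G$. Its shortest loops produce the order.

### Quoted results

Besides standard facts of ergodic theory and plane topology, we use the following.

1. **Closing lemma** [Ka, §3]. If an ergodic measure of a $C^{1+\alpha}$ diffeomorphism of a closed manifold has no zero Lyapunov exponent, every neighbourhood of its support contains a hyperbolic periodic orbit.
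2. **Ruelle's inequality** [Ru]. The entropy of an ergodic measure of a $C^1$ diffeomorphism of a closed manifold is at most the sum of its positive exponents.
3. **Quasiconformal compactness** [GM]. A sequence of $K$-quasiconformal homeomorphisms of $S^2$ has a subsequence that either converges uniformly to a $K$-quasiconformal homeomorphism, or converges to a constant locally uniformly off one point. Orientation-preserving 1-quasiconformal homeomorphisms are Möbius maps.
4. **Newman's theorem** [Ne]. There is $\eta>0$ such that a finite-order homeomorphism of $S^2$, all of whose powers are uniformly $\eta$-close to the identity, is the identity.
5. **Schur's theorem** [Sc]. A finitely generated periodic subgroup of $\mathrm{GL}_n(\mathbb C)$ is finite.
6. **Hopf's chord theorem** [Ho]. If a plane continuum contains two points differing by $v$, then for every integer $N\ge1$ it contains two points differing by $v/N$.
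7. **Kerékjártó's theorem** [CK]. An orientation-preserving finite-order homeomorphism of the plane is conjugate to a rotation.
8. **Isotopy** [EE]. A smooth diffeomorphism of $S^2$ or $\mathbb T^2$ homotopic to the identity is smoothly isotopic to it.

## 2. A priori growth bounds

In Sections 2–4, $M$ is $S^2$ or $\mathbb T^2$, and $G$ is a nontrivial finitely generated elliptic group of $C^{1+\alpha}$ diffeomorphisms homotopic to the identity. Fix a symmetric generating set $S$ with $k\ge2$ elements, and let $|g|$ denote word length. For a word $w=(s_1,\dots,s_n)\in S^n$, put $w_i=s_i\circ\cdots\circ s_1$. We also write $w$ for the map $w_n$.

Consider the skew product over the shift $\sigma$,
$$T:S^{\mathbb Z}\times M\to S^{\mathbb Z}\times M,\qquad T(\omega,x)=(\sigma\omega,\omega_0(x)).$$
Each ergodic $T$-invariant probability measure has two Lyapunov exponents $\chi_1\ge\chi_2$ along $M$.

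**Lemma 1.** *No ergodic measure of $T$ has $\chi_1>0>\chi_2$. Moreover, $h_{\rm top}(T)\le\log k$.*

*Proof.* We embed $T$ in a diffeomorphism, as in [HKR]. Fix a real number $b>k$. Take a smooth diffeomorphism $\phi$ of $S^2$ with a locally maximal affine horseshoe $\Lambda\cong S^{\mathbb Z}$ that has $k$ branches, expansion $b$ and contraction $1/b$. The sets $\Lambda_s=\{\omega_0=s\}$ lie in the interiors of disjoint closed discs.

Each $s\in S$ is isotopic to the identity by a $C^{1+\alpha}$ isotopy. To see this, join it along short geodesics to a $C^1$-close smooth diffeomorphism and apply (8). Hence there is a $C^{1+\alpha}$ family $(f_z)_{z\in S^2}$ of diffeomorphisms of $M$ with $f_z=s$ for $z$ near $\Lambda_s$.

The diffeomorphism $\widehat T(z,x)=(\phi(z),f_z(x))$ restricts to $T$ on $\Lambda\times M$, where its derivative is block diagonal. An ergodic measure $m$ of $T$ therefore has $\widehat T$-exponents $\pm\log b,\chi_1,\chi_2$.

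Suppose $\chi_1>0>\chi_2$. By (1), $\widehat T$ has hyperbolic periodic orbits arbitrarily near $\Lambda\times M$. By local maximality, such an orbit lies in $\Lambda\times M$. The word read along it has a hyperbolic fixed point, contradicting ellipticity.

Thus $\chi_1\le0$ or $\chi_2\ge0$. Ruelle's inequality, applied to $\widehat T$ or to $\widehat T^{-1}$ respectively, gives $h_m(T)\le\log b$. Let $b\downarrow k$ and use the variational principle. ∎

The next consequence is due to [HKR, §3].

**Lemma 2.** *If $G$ preserves an area, then $\max_{|g|\le n}\|Dg\|_\infty=e^{o(n)}$.*

*Proof.* Otherwise there are $c>0$, words $w$ of lengths $n\to\infty$, and unit vectors $v$ with $|Dw(v)|\ge e^{cn}$. Consider the empirical measures of the corresponding orbit segments for the lift of $T$ to $S^{\mathbb Z}\times T^1M$. They accumulate on an invariant measure for which $\log|D\omega_0(v)|$ has integral at least $c$. Some ergodic component has the same property, and its projection has $\chi_1\ge c$. Area preservation gives $\chi_2=-\chi_1$, contradicting Lemma 1. ∎

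Without an invariant area we have the following substitute. Here $\operatorname{len}$ denotes Euclidean length.

**Lemma 3.** *Suppose $M=\mathbb T^2$ and $G\subset\mathrm{Diff}^\infty(M)$. For every smooth loop $\gamma$,*
$$\limsup_{n\to\infty}\frac1n\log\Big(k^{-n}\sum_{w\in S^n}\operatorname{len}(w\gamma)\Big)\le0 .$$

*Proof.* We give Yomdin's argument [Yo] in the form needed here. Put $d_w(x,y)=\max_{0\le i\le n}d(w_ix,w_iy)$. Let $N(w,\delta)$ be the largest size of a $\delta$-separated set for $d_w$. Combining these sets over all $w\in S^n$ gives an $(n+1,\delta)$-separated set for $T$. So Lemma 1 gives, for each small $\delta>0$,
$$k^{-n}\sum_{w\in S^n}N(w,\delta)\le e^{o(n)}.\tag{2.1}$$

Let $A=\max_{s\in S}\|Ds\|_\infty\ge1$, and fix integers $r\ge2$ and $p\ge1$. Choose $\delta$ so small that $A^p\delta<1/10$ and $\delta^{i-1}\|D^if\|_\infty\le1$ for all $f\in S^p$ and $2\le i\le r$.

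Call an arc *small* if, after affine reparametrization by $[0,1]$, its derivatives of orders $1,\dots,r$ are bounded by $\delta$. Below, $C$ denotes constants depending only on $r$.

*Claim.* Let $c$ be a small arc, $f\in S^p$, and $B$ a closed ball of radius $\delta$. Then $(f\circ c)^{-1}(B)$ is covered by at most $CA^{p/r}$ intervals on each of which $f\circ c$ is small.

The chain rule gives $\|(f\circ c)^{(r)}\|_\infty\le CA^p\delta$. Cut $f\circ c$ into at most $CA^{p/r}$ pieces so that each reparametrized piece $u:[0,1]\to\mathbb T^2$ satisfies $\|u^{(r)}\|_\infty\le\delta$.

Lift $u$ to $\mathbb R^2$. It meets at most one lift of $B$, with centre $y$ say. Let $Q$ be the Taylor polynomial of $u$ at $0$ of degree $r-1$. The derivatives of $u-Q$ of orders $0,\dots,r$ are bounded by $\delta$. Hence $u^{-1}(B)$ lies in $\{|Q-y|\le2\delta\}$, which is a union of at most $2r$ intervals.

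Reparametrize each of these intervals affinely by $[0,1]$. All norms on polynomials of degree less than $r$ are equivalent. So the derivatives of $Q$, and hence those of $u$, of orders $1,\dots,r$ are now at most $C\delta$. A further subdivision into $C$ pieces proves the claim.

Now cut $\gamma$ into $n_0$ small arcs, and let $w\in S^{np}$. The torus is covered by $N(w,\delta)$ closed $d_w$-balls of radius $\delta$. For such a ball, centred at $x$, apply the claim successively to the $n$ blocks of $w$, using the balls $B(w_{ip}x,\delta)$. Small arcs have length at most $\delta$, so
$$\operatorname{len}(w\gamma)\le \delta\, n_0\,N(w,\delta)\,(CA^{p/r})^n .$$
Appending fewer than $p$ letters multiplies length by at most $A^p$. By (2.1), the limsup in the lemma is therefore at most $(\log C)/p+(\log A)/r$. Let $p\to\infty$, and then $r\to\infty$. ∎

## 3. The sphere

Assume the hypotheses of Theorem C.

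**Lemma 4.** *For every $\varepsilon>0$ there is a smooth Riemannian metric on $S^2$ for which every $s\in S$ is $e^{4\varepsilon}$-bi-Lipschitz.*

*Proof.* In the manner of Rota and Strang [RS], put
$$\|v\|_x=\sup_{g\in G}e^{-\varepsilon|g|}\,|D_xg(v)|.$$
By Lemma 2, all terms outside a fixed finite subset of $G$ are at most the term $g=1$. So this is a continuous family of norms. Since $|gs|$ and $|g|$ differ by at most one, the unit balls $B_x$ satisfy
$$e^{-\varepsilon}B_{s(x)}\subset D_xs(B_x)\subset e^{\varepsilon}B_{s(x)}.\tag{3.1}$$

We convert these norms into inner products by the Binet–Legendre construction [MT]. A symmetric convex body $B$ in a plane $V$ defines a positive definite quadratic form on $V^*$,
$$q_B(\xi)=\frac1{\operatorname{vol}B}\int_B\xi(v)^2\,dv,$$
and hence an inner product on $V$. This construction is continuous in $B$ and commutes with linear isomorphisms. If $e^{-\varepsilon}B'\subset B\subset e^{\varepsilon}B'$, comparing the integrals and the volumes gives
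$$e^{-6\varepsilon}q_{B'}\le q_B\le e^{6\varepsilon}q_{B'}.$$

By (3.1), we obtain a continuous Riemannian metric for which the generators are $e^{3\varepsilon}$-bi-Lipschitz. Approximate it uniformly by a smooth metric. ∎

Call an area on $S^2\subset\mathbb R^3$ *balanced* if each of the three hemispheres $\{x_i>0\}$ has measure $1/2$. The next lemma is a variant of Hersch's normalization [Her].

**Lemma 5.** *Every area $\mu$ has a balanced image under some Möbius map.*

*Proof.* For $p$ in the open unit ball, let $\tau_p$ be the hyperbolic translation along a diameter that takes $0$ to $p$. Put
$$\Phi_i(p)=\int\operatorname{sign}(x_i)\,d(\tau_p)_*\mu,\qquad i=1,2,3.$$
The map $\Phi=(\Phi_1,\Phi_2,\Phi_3)$ is continuous, because circles have measure zero.

As $|p|\to1$, the measure $(\tau_p)_*\mu$ concentrates near $p/|p|$, uniformly in the direction of $p$. Therefore, on a sphere $|p|=t$ with $t$ close to $1$, we have $\Phi_i(p)p_i>0$ whenever $|p_i|$ is maximal. On this sphere $\Phi(p)$ is never a nonpositive multiple of $p$, so $\Phi/|\Phi|$ has degree one. Hence $\Phi$ has a zero. ∎

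**Lemma 6.** *Let $\mathcal F$ be the set of 2-quasiconformal homeomorphisms of $S^2$ that preserve some balanced area. The uniform closure of $\mathcal F$ is compact and consists of homeomorphisms.*

*Proof.* Otherwise, by (3), there are $f_n\in\mathcal F$ and points $a,a'$ with $f_n\to a$ locally uniformly on $S^2\setminus\{a'\}$.

Suppose $a\ne a'$. For large $n$, $f_n$ maps a small closed disc around $a$ into its interior. This is impossible for a map preserving an area.

Suppose $a=a'$. One of the six open coordinate hemispheres, say $H$, contains $a$. For large $n$, $f_n$ maps $S^2\setminus H$ onto a compact subset of $H$. For any balanced area, the first set has measure $1/2$ and the second has measure less than $1/2$. This is again impossible. ∎

**Proof of Theorem C.** Apply Lemma 4 with $\varepsilon_j=1/(20j)$. By uniformization, there is a smooth conformal diffeomorphism $\psi_j$ from the resulting metric to the round sphere. Each map $g_j=\psi_jg\psi_j^{-1}$ is then $e^{8\varepsilon_j|g|}$-quasiconformal.

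By Lemma 5, after composing $\psi_j$ with a Möbius map, we may assume that $\psi_j$ sends the invariant area to a balanced one. Thus, for each $g\in G$, we have $g_j\in\mathcal F$ for all large $j$.

By Lemma 6, along a subsequence the maps $s_j$ converge uniformly to homeomorphisms for all $s\in S$. The limits are $K$-quasiconformal for every $K>1$, so they are Möbius maps. Composition is continuous, so $g_j\to\rho(g)$ for a homomorphism $\rho:G\to\mathrm{PSL}_2(\mathbb C)$.

The image of $\rho$ lies in $\overline{\mathcal F}$. It is therefore relatively compact in $\mathrm{PSL}_2(\mathbb C)$, and a final Möbius conjugation puts it in $\mathrm{SO}(3)$. ∎

**Corollary 7.** *If in addition $G$ is periodic, then $G$ is finite.*

*Proof.* Let $g\in\ker\rho$ have order $n$. The finitely many maps $g_j,g_j^2,\dots,g_j^{n}$ all converge uniformly to the identity. By Newman's theorem, $g_j$ is the identity for large $j$, so $g=1$. Thus $G$ embeds in $\mathrm{SO}(3)$, and Schur's theorem applies. ∎

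## 4. The torus

Assume the hypotheses of Theorem D, with $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. Elements of $\widetilde G$ commute with $\mathbb Z^2$, so each is at bounded distance from the identity.

### 4.1. Shortest loops

For an integer $j\ge1$ and a rectifiable path $c$ in $\mathbb T^2$, define
$$\ell_j(c)=\sum_{n\ge0}(1+1/j)^{-n}\,k^{-n}\sum_{w\in S^n}\operatorname{len}(wc)\ \in[0,\infty].$$
Paths in $\mathbb R^2$ are measured by their projections. The functional $\ell_j$ is additive under concatenation and independent of parametrization. It is at least $\operatorname{len}$, and it is lower semicontinuous under uniform convergence. Shifting the index $n$ gives
$$\frac1k\sum_{s\in S}\ell_j(sc)\le(1+1/j)\,\ell_j(c).\tag{4.1}$$

Let $L_j$ be the infimum of $\ell_j$ over non-contractible loops. By Lemma 3, $1\le L_j<\infty$. By the Arzelà–Ascoli theorem and lower semicontinuity, the infimum is attained by a loop $\gamma_j$, which we parametrize by $\mathbb R/\mathbb Z$ at constant speed.

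The loop $\gamma_j$ is simple. Otherwise it would split into two loops of positive length, one of which would be non-contractible and $\ell_j$-shorter.

For $g\in G$, define the *excess* $e_j(g)\ge0$ by
$$\ell_j(g\gamma_j)=(1+e_j(g))L_j .$$
Use the same notation for lifts of $g$. We have $e_j(1)=0$. Since all excesses are nonnegative, (4.1) gives
$$e_j(sg)\le k\big[(1+1/j)(1+e_j(g))-1\big].$$
By induction on word length,
$$\lim_{j\to\infty}e_j(g)=0\qquad\text{for every fixed }g.\tag{4.2}$$

The cut-and-paste arguments in the next two lemmas are in the spirit of Hedlund [Hed].

**Lemma 8.** *Let $z\in\mathbb Z^2\setminus\{0\}$, and let $N\ge i\ge0$ be integers. Every rectifiable path $c$ in $\mathbb R^2$ with displacement $Nz$ satisfies $\ell_j(c)\ge iL_j$.*

*Proof.* We use induction on $i$; the case $i=0$ is trivial. For $i\ge1$, Hopf's theorem gives $t<t'$ with $c(t')-c(t)=\pm z$. This subpath projects to a non-contractible loop, so it contributes at least $L_j$. Remove it, and join the two remaining pieces by an integer translation. The new path has displacement $(N\mp1)z$, and $N\mp1\ge i-1$. ∎

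### 4.2. Directed paths

Lift $\gamma_j$ to $\lambda_j:\mathbb R\to\mathbb R^2$. This is a proper embedding, with $\lambda_j(t+1)=\lambda_j(t)+h_j$ for some $h_j\in\mathbb Z^2\setminus\{0\}$.

Fix a nonprincipal ultrafilter on the positive integers. "Almost all $j$" means all $j$ in a set belonging to this ultrafilter. From now on we omit the index $j$ from $\lambda,h,\ell,L,e$. For $a\in\widetilde G$, put
$$\lambda_a=a\circ\lambda,\qquad x_a=\lambda_a(0),\qquad \lambda_a^+=\lambda_a([0,\infty)),\qquad\lambda_a^-=\lambda_a((-\infty,0]).$$

Every $\lambda_a$ is a properly embedded line with $\lambda_a(t+1)=\lambda_a(t)+h$. Its complement has two components. A point is *above* $\lambda_a$ if it lies in the component containing $\{x:\det(h,x)>R\}$ for large $R$. It is *below* $\lambda_a$ if it lies in the other component, which contains $\{x:\det(h,x)<-R\}$. Each $g\in\widetilde G$ maps the points above $\lambda_a$ to the points above $\lambda_{ga}$.

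A *forward arc* of $\lambda_a$ is a restriction $\lambda_a|_{[t,t']}$ with $t\le t'$.

**Definition.** Write $a\to b$ if there are a finite set $F\subset\widetilde G$ and an integer $m$, both independent of $j$, with the following property. For almost all $j$, some path from $x_a$ to $x_b$ is a concatenation of at most $m$ forward arcs of lines $\lambda_g$ with $g\in F$.

This relation is reflexive, transitive and invariant under left multiplication.

**Lemma 9.** *There is no nonzero $z\in\mathbb Z^2$ with $1\to z\to1$.*

*Proof.* Suppose there is. Then there are $F$ and $m$ such that, for almost all $j$, some closed path $c$ in $\mathbb R^2$ passes through $x_1$ and $x_1+z$ and consists of at most $m$ forward arcs
$$c_i=\lambda_{g_i}|_{[t_i,t_i']},\qquad g_i\in F.$$
In particular, $L\le\ell(c)<\infty$.

Put $\eta=\max_{g\in F}e(g)$, $n_i=\lceil t_i'-t_i\rceil$ and $N=\sum_i n_i$. The arc $c_i$ contains at least $n_i-1$ full periods. Therefore
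$$N\le m+\ell(c)/L.\tag{4.3}$$

Complete $c_i$ to $n_i$ full periods by the arc $c_i'=\lambda_{g_i}|_{[t_i',\,t_i+n_i]}$. The displacements of $c_i$ and $c_i'$ add up to $n_ih$, and
$$\ell(c_i)+\ell(c_i')\le n_i(1+\eta)L.$$

The arc $c_i'$ starts at the end of $c_i$ and finishes at an integer translate of the start of $c_i$. So suitable integer translates of the arcs $c_i'$ concatenate, in decreasing order of $i$, to a single path. Since $c$ is closed, this path has displacement $Nh$. Lemma 8 gives $\sum_i\ell(c_i')\ge NL$, and hence $\ell(c)\le\eta NL$.

Together with (4.3), this gives
$$(1-\eta)\,\ell(c)/L\le\eta m .$$
By (4.2), $\eta\to0$ as $j\to\infty$. This contradicts $\ell(c)\ge L$. ∎

### 4.3. Completing the order

We now extend $\to$ to a total preorder, using the idea behind the left-to-right order of a planar lattice [KR].

Write $a\parallel b$ if neither $a\to b$ nor $b\to a$. In that case, for almost all $j$,
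$$\lambda_a^+\cap\lambda_b^-=\lambda_b^+\cap\lambda_a^-=\varnothing.\tag{4.4}$$
In particular, $x_b\notin\lambda_a$ and $x_a\notin\lambda_b$. All statements below about the positions of points are meant for almost all $j$.

**Lemma 10.** *If $a\to b$, $a\parallel c$ and $b\parallel c$, then $x_a$ and $x_b$ lie on the same side of $\lambda_c$.*

*Proof.* Take paths witnessing $a\to b$. If they met $\lambda_c^-$ for almost all $j$, we would have $a\to c$. If they met $\lambda_c^+$ for almost all $j$, we would have $c\to b$. So they avoid $\lambda_c$ for almost all $j$. ∎

**Lemma 11.** *Let $E\subset\widetilde G$ be finite and nonempty, with $a\parallel b$ for all distinct $a,b\in E$. Then for some $a\in E$, the point $x_a$ is above $\lambda_b$ for every $b\in E\setminus\{a\}$. The same statement holds with "below".*

*Proof.* Fix $j$ such that (4.4) holds for all distinct $a,b\in E$. The closed sets $X^\pm=\bigcup_{a\in E}\lambda_a^\pm$ satisfy
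$$X^+\cap X^-=\{x_a:a\in E\}.$$
Put $X=X^+\cup X^-$. Let $\Omega$ be the component of $\mathbb R^2\setminus X$ containing $\{x:\det(h,x)>R\}$ for large $R$. It lies above every $\lambda_a$ with $a\in E$, and it is invariant under translation by $h$.

The complement of $\Omega$ is connected. Indeed, it contains the closed lower sides of the lines. These sides share a half-plane, so their union is connected, and it contains $X$. Every other component of $\mathbb R^2\setminus X$ has closure meeting $X$.

The plane is unicoherent: two closed connected sets that cover it have connected intersection. Thus $\partial\Omega=\overline\Omega\cap(\mathbb R^2\setminus\Omega)$ is connected. It is also nonempty, contained in $X$, and invariant under translation by $h$.

The function $\langle\cdot,h\rangle$ is bounded below on $X^+$ and bounded above on $X^-$. So $\partial\Omega$ meets both sets. Being connected, it contains a point of $X^+\cap X^-$, say $x_a$. For $b\ne a$, this point lies in the closed upper side of $\lambda_b$ but not on $\lambda_b$. Hence it is above $\lambda_b$.

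Since $E$ is finite, the same $a$ works for almost all $j$. The argument for "below" is symmetric. ∎

Write $a\lhd b$ if $a\parallel b$ and $x_b$ is above $\lambda_a$. Apply both parts of Lemma 11 to $E=\{a,b\}$. They show that when $a\parallel b$, exactly one of $a\lhd b$ and $b\lhd a$ holds. Thus, when $a\parallel b$, we have $a\lhd b$ if and only if $x_a$ is below $\lambda_b$.

**Proof of Theorem D.** Define $a\le b$ to mean that $a\to b$ or $a\lhd b$. This relation is reflexive, total and left-invariant. To prove transitivity, suppose $a\le b\le c$. There are four cases.

* **$a\to b\to c$.** Then $a\to c$.
* **$a\to b\lhd c$.** We cannot have $c\to a$, since this would give $c\to b$. So either $a\to c$ or $a\parallel c$. In the second case, $x_b$ is below $\lambda_c$, and so is $x_a$ by Lemma 10. Hence $a\lhd c$.
* **$a\lhd b\to c$.** We cannot have $c\to a$, since this would give $b\to a$. So either $a\to c$ or $a\parallel c$. In the second case, $x_b$ is above $\lambda_a$, and so is $x_c$ by Lemma 10. Hence $a\lhd c$.
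* **$a\lhd b\lhd c$.** The points $x_a$ and $x_c$ lie on opposite sides of $\lambda_b$, so $a\parallel c$ by Lemma 10. Apply Lemma 11 to $\{a,b,c\}$. The point that lies above the other two lines is neither $x_a$ nor $x_b$. So it is $x_c$, and $a\lhd c$.

Finally, $a\le b\le a$ forces $a\to b\to a$. By Lemma 9 and left invariance, the preorder is antisymmetric on $\mathbb Z^2$. ∎

**Corollary 12.** *If in addition $G$ is periodic, then $G$ is abelian and finite.*

*Proof.* Every $g\in\widetilde G$ has a power $g^n$, with $n\ge1$, in the central subgroup $\mathbb Z^2$.

Suppose $1\le g\le1$. By left invariance and transitivity, $1\le g^n\le1$, so $g^n=1$. By Kerékjártó's theorem, $g$ is conjugate to a rotation. Its fixed set is nonempty and $\mathbb Z^2$-invariant, hence infinite. Thus $g=1$. So $\le$ is a left-invariant total *order* on $\widetilde G$.

In such an order, $g>1$ if and only if $g^n>1$. For every $a\in\widetilde G$ we have $(aga^{-1})^n=g^n$. So conjugation preserves the set of positive elements, and the order is also right-invariant.

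In a bi-invariant order, $u<v$ implies $u^n<v^n$. The equality $(aga^{-1})^n=g^n$ therefore gives $aga^{-1}=g$. Hence $G$ is abelian. Being finitely generated and periodic, it is finite. ∎

## 5. Proofs of Theorems A and B

Let $G$ be a finitely generated periodic group acting on $M$ as in either theorem.

If $M$ is non-orientable, each element has a unique orientation-preserving lift to the orientation double cover. This gives a faithful action of $G$ of the same regularity, which preserves an area if the original action does. The cover is a sphere only when $M=\mathbb{RP}^2$. So we may assume that $M$ is orientable.

Finite-index subgroups of $G$ are finitely generated, and it suffices to prove that one of them is finite.

* If $M$ is neither $S^2$ nor $\mathbb T^2$, then $G$ is finite by [GL2].
* If $M=S^2$, we are in the setting of Theorem A. Apply Corollary 7 to the orientation-preserving subgroup.
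* If $M=\mathbb T^2$, Theorem A is contained in [GL1]. For Theorem B, the image of $G$ in $\mathrm{GL}_2(\mathbb Z)$ under the action on homology is finite, by Schur's theorem. The kernel consists of diffeomorphisms homotopic to the identity, and it is finite by Corollary 12. ∎
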